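\documentclass[reqno,12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\res}{\mathop{\hbox{\vrule height 7pt width .5pt depth 0pt
\vrule height .5pt width 6pt depth 0pt}}\nolimits}
\newcommand{\Haus}[1]{{\mathscr S}^{#1}}
\newcommand{\Leb}[1]{{\mathscr L}^{#1}}
\newcommand{\Cyl}{{\mathcal C}}
\newcommand{\Mx}{{\mathcal M}}
\newcommand{\Capa}{{\rm Cap}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Pointwise blow-up and Federer's theorem\\ for sets of finite perimeter in Wiener spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

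\begin{document}

\maketitle

\begin{abstract}
We prove that a set of finite perimeter in an infinite-dimensional Gaussian space has density $0$, $1/2$ or $1$ outside a set of zero $1$-capacity, the density being the full limit as $t\downarrow0$ of the Ornstein-Uhlenbeck semigroup. The blow-ups converge to a halfspace at almost every point for the surface measure, and this measure is carried by countably many $C^1$ graphs. For an arbitrary Borel set, the perimeter equals the codimension-one Hausdorff measure of the essential boundary. The main tools are a sharp Lusin approximation of $BV$ functions and a dimension-free capacitary maximal inequality.
\end{abstract}

\section{Introduction}

Sets of finite perimeter in a Wiener space $(X,\gamma)$ were introduced by Fukushima and Hino \cite{Fu,FH}, and their fine properties have been studied in \cite{Hi,AMMP,AMP,AF,AFR,AMP2}. The purpose of this paper is to prove in this setting the pointwise structure theorems of De~Giorgi and Federer.

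Let us recall what these theorems say in $\R^m$ (see \cite{DG,Fe,AFP}). If $E$ has finite perimeter, then at $|D\chi_E|$-almost every point $x$ the sets $(E-x)/r$ converge to a halfspace as $r\downarrow0$, and $|D\chi_E|$ is carried by countably many $C^1$ hypersurfaces. At $\Haus{m-1}$-almost every other point $E$ has density $0$ or $1$. Consequently $|D\chi_E|$ is the restriction of the spherical Hausdorff measure $\Haus{m-1}$ to the essential boundary, the set of points where the density is neither $0$ nor $1$. Conversely, by Federer's criterion \cite[4.5.11]{Fe}, a set whose essential boundary has finite $\Haus{m-1}$-measure has finite perimeter.

In infinite dimensions the density theorem for balls may fail \cite{Pr}. Ambrosio and Figalli \cite{AF} proposed to measure densities with the Ornstein-Uhlenbeck semigroup $T_t$, defined at every point by Mehler's formula. This corresponds to the rescaling
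$$
E_{x,t}:=\frac{E-e^{-t}x}{\sigma_t},\qquad \sigma_t:=\sqrt{1-e^{-2t}},\qquad T_t\chi_E(x)=\gamma(E_{x,t}).
$$
Let $E$ have finite perimeter, and write $D_\gamma\chi_E=\nu_E|D_\gamma\chi_E|$, where $\nu_E$ is a Borel map into the unit sphere of the Cameron-Martin space $H$. The main result of \cite{AF} is that $T_t\chi_E\to1/2$ in $L^2(X,|D_\gamma\chi_E|)$. It is also shown there that, if $t_i\downarrow0$ fast enough (depending on $E$), then
\begin{equation}\label{eAF}
|D_\gamma\chi_E|=\Haus{\infty-1}\res\Bigl\{x:\ \lim_{i\to\infty}T_{t_i}\chi_E(x)=\frac12\Bigr\}.
\end{equation}
Here $\Haus{\infty-1}$ is a variant of the Hausdorff measure $\Haus{\infty-1}_{FDP}$ of Feyel and de La Pradelle \cite{FP}, and $\Haus{\infty-1}\le\Haus{\infty-1}_{FDP}$. Formula \eqref{eAF} is a coordinate-free version of an earlier one by Hino \cite{Hi}. Ambrosio, Figalli and Runa \cite[Theorem~1.1]{AFR} then proved that
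\begin{equation}\label{eAFR}
\lim_{t\downarrow0}\int_X\gamma\bigl(E_{x,t}\triangle S_{\nu_E(x)}\bigr)\,d|D_\gamma\chi_E|(x)=0,
\end{equation}
where $S_\nu:=\{\hat\nu>0\}$ is the halfspace with inner normal $\nu$. As for rectifiability, Ambrosio, Miranda and Pallara \cite{AMP} showed that $|D_\gamma\chi_E|$ is carried by countably many graphs of Sobolev functions.

These results stop short of the finite-dimensional ones in three respects:
\begin{itemize}
\item[(i)] the convergence is in the mean, so pointwise limits are known only along sequences of times which depend on $E$;
\item[(ii)] the graphs are not known to be Lipschitz;
\item[(iii)] they do not show that the density is $0$ or $1$ at $\Haus{\infty-1}$-almost all the remaining points, nor that the size of the set of points of intermediate density controls the perimeter.
\end{itemize}
We remove all three restrictions. In particular, no sequence of times appears in the following definition.

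\begin{definition}[Densities and essential boundary]\label{ddens}
For a Borel set $E\subset X$ and $\theta\in[0,1]$ we put
$$
E^\theta:=\Bigl\{x\in X:\ \lim_{t\downarrow0}T_t\chi_E(x)=\theta\Bigr\},\qquad \partial^*E:=X\setminus(E^0\cup E^1).
$$
\end{definition}

Our first result is De~Giorgi's theorem. In the statement, a $C^1_H$ graph is the graph of a bounded continuous function whose gradient along $H$ is a bounded continuous $H$-valued map; the precise definition is in Section~\ref{sprel}.

\begin{theorem}\label{tblow}
Let $E$ be a Borel set of finite perimeter in $(X,\gamma)$. Then $|D_\gamma\chi_E|$ is concentrated on a Borel set $\Sigma$ such that
\begin{equation}\label{eblow}
\lim_{t\downarrow0}\gamma\bigl(E_{x,t}\triangle S_{\nu_E(x)}\bigr)=0\qquad\text{for every $x\in\Sigma$.}
\end{equation}
In particular $\Sigma\subset E^{1/2}$. Moreover, there are countably many $C^1_H$ graphs such that each $x\in\Sigma$ lies on one of them, with $\nu_E(x)$ normal to that graph at $x$.
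\end{theorem}

The second result describes the remaining points. We call a set \emph{polar} if it has zero $1$-capacity (see Section~\ref{scap}). Polar sets are negligible both for $\Haus{\infty-1}$ and for $\Haus{\infty-1}_{FDP}$.

\begin{theorem}\label{tdens}
Let $E$ and $\Sigma$ be as in Theorem~\ref{tblow}. Then $\partial^*E\setminus\Sigma$ is polar. Hence, outside a polar set, $\lim_{t\downarrow0}T_t\chi_E(x)$ exists and belongs to $\{0,1/2,1\}$.
\end{theorem}

The third result contains Federer's criterion, since no assumption is made on $E$. We write $P_\gamma(E):=|D_\gamma\chi_E|(X)$, with $P_\gamma(E):=\infty$ if $E$ does not have finite perimeter.

\begin{theorem}\label{tfed}
For every Borel set $E\subset X$,
\begin{equation}\label{efed}
P_\gamma(E)=\Haus{\infty-1}(\partial^*E)=\Haus{\infty-1}_{FDP}(\partial^*E).
\end{equation}
If this number is finite, then
\begin{equation}\label{erep}
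|D_\gamma\chi_E|=\Haus{\infty-1}\res E^{1/2}=\Haus{\infty-1}\res\partial^*E,
\end{equation}
and the same holds with $\Haus{\infty-1}_{FDP}$ in place of $\Haus{\infty-1}$.
\end{theorem}

In $\R^m$ statements of this kind rest on covering theorems, or on the weak $(1,1)$ bound for the maximal function. In infinite dimensions the weak $(1,1)$ bound for $\sup_tT_t$ is an open problem, recently shown to be equivalent to the Stein-Str\"omberg problem for Euclidean balls \cite{WYZ}. We use two substitutes. The first is the following approximation theorem.

\begin{theorem}\label{tlusin}
Let $u\in BV(X,\gamma)$.
\begin{itemize}
\item[(a)] For every $\lambda>0$ there is a Borel function $g$ such that $|g(x+h)-g(x)|\le\lambda|h|$ for all $x\in X$, $h\in H$, and
$$
\gamma(\{u\ne g\})\le\frac{|D_\gamma u|(X)}{\lambda}.
$$
\item[(b)] For every $\eps>0$ there is $g\in C^1_H(X)$ with $\gamma(\{u\neq g\})<\eps$.
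\end{itemize}
\end{theorem}

The constant $1$ in (a) is optimal. Lipschitz approximation in the sense of Lusin was obtained by Ambrosio, Bru\`e and Trevisan \cite{ABT} in $W^{1,p}(X,\gamma)$, $p>1$, and by Shaposhnikov \cite{Sh} for gradients in $L\log L$. The cases of $W^{1,1}$ and $BV$ are recorded as open in \cite{Sh}. We obtain $g$ by projecting, in $L^2$, on the convex set of $\lambda$-Lipschitz functions, a constraint familiar from sandpile models \cite{AEW}. The idea of replacing a stopping-time decomposition by a variational problem comes from the work of Ouyang, Spector and Stockdale on Riesz transforms \cite{OSS} (see \cite{GM} for the Gaussian case), where a fractional obstacle problem is used.

The second substitute is a weak-type inequality for $\sup_tT_t$ with respect to the capacity, Proposition~\ref{pmax}. We prove it by representing $T_{2t}$ through a reverse martingale, as in Rota's theorem \cite{Ro}, and by differentiating the maximum of this martingale with respect to the starting point. A Euclidean relative, with dimensional constants, is Weigt's bound \cite{We} for the variation of the maximal function of a characteristic function.

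As an application we obtain the existence of one-sided values of $BV$ functions, in the spirit of the Federer-Vol'pert theorem. Jump sets and approximate limits in Wiener spaces were previously studied in \cite{AMP2}.

\begin{corollary}\label{cbv}
Let $u\in BV(X,\gamma)$ be bounded and Borel. For every $x$ outside a polar set there are numbers $u^-(x)\le u^+(x)$ and a unit vector $\nu\in H$ such that, as $t\downarrow 0$,
$$
u(e^{-t}x+\sigma_t\,\cdot\,)\to u^+(x)\chi_{S_\nu}+u^-(x)\chi_{X\setminus S_\nu}\qquad\text{in $L^1(X,\gamma)$.}
$$
In particular $T_tu(x)\to(u^+(x)+u^-(x))/2$. Up to a polar set, $\{u^-<u^+\}$ is covered by countably many $C^1_H$ graphs.
\end{corollary}

In the appendix we show that $|D_\gamma\chi_E|$ is also concentrated on the reduced boundary proposed in \cite[Definition~7.2]{AMP}; a weak form of this was proved in \cite{AF}. One feature of the finite-dimensional blow-up is not proved here: we do not know whether $P_\gamma(E_{x,t})$ converges to the perimeter of a halfspace at $|D_\gamma\chi_E|$-almost every point. Already for subgraphs, this seems to require the almost everywhere convergence of $T_tf$ for $f\in L^1$, which is open (see \cite{WYZ}).

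\section{Notation and preliminary results}\label{sprel}

Throughout, $\gamma$ is a centered nondegenerate Gaussian measure on a separable Banach space $X$; see \cite{Bo} for the general theory. We write $|\cdot|$ for the norm of $H$, $h\mapsto\hat h$ for the canonical isometry of $H$ into $L^2(X,\gamma)$, and $\tilde H:=\{h\in H:\ \hat h\in X^*\}$. Norms $\|\cdot\|_p$ refer to $\gamma$. The standard Gaussian measure in $\R^m$ is $\gamma_m=G_m\Leb{m}$.

If $F\subset\tilde H$ has orthonormal basis $h_1,\dots,h_m$, we put $\Pi_Fx:=\sum_i\hat h_i(x)h_i$ and $Y:=\ker\Pi_F$, and we identify $F$ with $\R^m$. Then $X=F\oplus Y$ and $\gamma=\gamma_m\otimes\gamma_Y$, where $(Y,\gamma_Y)$ is a Wiener space with Cameron-Martin space $F^\perp$. We write $x=(z,y)$, and $B_y:=\{z:\ (z,y)\in B\}$ for $B\subset X$.

Let $C_b^\infty(\R^m)$ be the class of smooth functions which are bounded together with all their derivatives. We denote by $\Cyl(X)$ the space of cylindrical functions $f\circ\Pi_F$, with $F\subset\tilde H$ finite-dimensional and $f\in C^\infty_b(F)$, and by $\nabla$ the gradient along $H$. The spaces $W^{1,p}(X,\gamma)$ and $C^1_H(X)$ are the completions of $\Cyl(X)$ for the norms
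$$
\|g\|_p+\|\nabla g\|_p\qquad\text{and}\qquad\sup_X|g|+\sup_X|\nabla g|
$$
respectively. Thus, for $g\in C^1_H(X)$, both $g$ and $\nabla g:X\to H$ are bounded and continuous for the norm of $X$. A \emph{$C^1_H$ graph} is a set $\{g(y)h+y:\ y\in Y\}$, where $h\in\tilde H$ is a unit vector, $Y=\ker\hat h$ and $g\in C^1_H(Y)$. Its unit normals at the point $(g(y),y)$ are $\pm n_g(y)$, where
$$
n_g(y):=\frac{\nabla g(y)-h}{\sqrt{1+|\nabla g(y)|^2}}.
$$

\subsection{$BV$ functions}

A function $u\in L\log^{1/2}L(X,\gamma)$ belongs to $BV(X,\gamma)$ if there is an $H$-valued measure $D_\gamma u$ of finite total variation with
$$
\int_Xu\,(\partial_h\phi-\hat h\phi)\,d\gamma=-\int_X\phi\,d\langle D_\gamma u,h\rangle\qquad\forall\phi\in\Cyl(X),\ h\in H.
$$
We put $\|u\|_{BV}:=\|u\|_1+|D_\gamma u|(X)$. We use the following facts from \cite{FH,AMMP}; see \cite[Proposition~2.5]{AF} for the semicontinuity on open sets and \cite[Theorem~4.2]{AMP} for (B4).
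\begin{itemize}
\item[(B1)] $|D_\gamma u|(X)$ is the supremum of $\int_Xu\sum_{i=1}^m(\partial_{h_i}\phi_i-\hat h_i\phi_i)\,d\gamma$ over all finite orthonormal systems $(h_i)$ in $\tilde H$ and all $\phi_i\in\Cyl(X)$ with $\sum_i\phi_i^2\le1$. If the supremum is finite, then $u\in BV(X,\gamma)$.
\item[(B2)] For $O$ open, $u\mapsto|D_\gamma u|(O)$ is lower semicontinuous in $L^1$. Each $u\in BV(X,\gamma)$ is the $L^1$ limit of functions $u_n\in\Cyl(X)$ with $\|\nabla u_n\|_1\to|D_\gamma u|(X)$, and we can take $0\le u_n\le1$ if $0\le u\le1$. It follows that $|\nabla u_n|\gamma\to|D_\gamma u|$ in duality with $C_b(X)$.
\item[(B3)] If $u\in BV(X,\gamma)$, then $\{u>s\}$ has finite perimeter for a.e.\ $s\in\R$.
\item[(B4)] If $u\in BV(X,\gamma)$ is bounded and $X=F\oplus Y$ as above, then $u(\cdot,y)\in BV(F,\gamma_m)$ for $\gamma_Y$-a.e.\ $y$. Denoting by $\pi_F:H\to F$ the orthogonal projection, we have
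$$
|\pi_FD_\gamma u|(B)=\int_Y|D_{\gamma_m}u(\cdot,y)|(B_y)\,d\gamma_Y(y)\qquad\text{for all Borel sets $B$.}
$$
\end{itemize}
From (B2) we get, for bounded nonnegative $u,v\in BV(X,\gamma)$,
\begin{equation}\label{esub}
\|u\vee v\|_{BV}+\|u\wedge v\|_{BV}\le\|u\|_{BV}+\|v\|_{BV}.
\end{equation}

\subsection{The OU semigroup and its maximal operator}

For $f$ bounded and Borel, and for every $x\in X$, we set
$$
T_tf(x):=\int_Xf(e^{-t}x+\sigma_tx')\,d\gamma(x'),\qquad \Mx f(x):=\sup_{t>0}T_t|f|(x).
$$
The semigroup law holds at every point, and $T_tf(x)\to f(x)$ as $t\downarrow0$ whenever $f$ is continuous at $x$. The semigroup of $(Y,\gamma_Y)$ is denoted by $T^Y_t$. We recall that $\|\nabla T_tf\|_2\le C_t\|f\|_2$, and that $|\nabla T_tf|\le T_t|\nabla f|$ for $f\in\Cyl(X)$.

If $f\geq0$ is lower semicontinuous, then so is $(t,x)\mapsto T_tf(x)$, by Fatou's lemma. In this case $\Mx f$ is lower semicontinuous and is a supremum over rational times, so Stein's maximal theorem \cite[Chapter~III]{St} gives
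\begin{equation}\label{estein}
\|\Mx f\|_2\le C\|f\|_2.
\end{equation}
For a general bounded Borel $f$, the function $|f|$ has bounded lower semicontinuous majorants with almost the same $L^2$ norm. Hence \eqref{estein} and the density of $C_b(X)$ in $L^2$ give
\begin{equation}\label{eae}
\lim_{t\downarrow0}T_tf(x)=f(x)\qquad\text{for $\gamma$-a.e.\ $x$.}
\end{equation}

\subsection{Hausdorff measures of codimension one}

Let $F\subset H$ have finite dimension $m\geq1$, and let $\gamma_{F^\perp}$ be the centered Gaussian measure on $X$ with Cameron-Martin space $F^\perp$. If $F\subset\tilde H$, this is $\gamma_Y$. For $B$ Borel put
$$
\Haus{\infty-1}_F(B):=\int_X\int_{\{z\in F:\ z+y\in B\}}G_m\,d\Haus{m-1}\,d\gamma_{F^\perp}(y).
$$
By \cite{FP} these measures are well defined and increase with $F$. Hence
$$
\Haus{\infty-1}:=\sup_{F\subset\tilde H}\Haus{\infty-1}_F,\qquad \Haus{\infty-1}_{FDP}:=\sup_{F\subset H}\Haus{\infty-1}_F
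$$
are Borel measures. We extend them to all sets by taking the infimum over Borel supersets, so the measurability of $E^\theta$ and $\partial^*E$ will play no role.

\subsection{Capacity}\label{scap}

A function $u\in BV(X,\gamma)$ is \emph{admissible} for $A\subset X$ if $0\le u\le1$ and $u=1$ $\gamma$-a.e.\ on an open set containing $A$. The $1$-capacity of $A$ is
$$
\Capa(A):=\inf\{\|u\|_{BV}:\ u\text{ admissible for }A\}.
$$
The proof of (a) below is the usual one, see \cite{HK}.

\begin{lemma}\label{lcap}
{\rm (a)} If $A_k\uparrow A$, then $\Capa(A_k)\uparrow\Capa(A)$. Moreover, $\Capa$ is countably subadditive.

{\rm (b)} Every polar set is contained in a polar Borel set $N$ with $\Haus{\infty-1}(N)=0$.
\end{lemma}

\begin{proof}
(a) Let $u_k$ be admissible for $A_k$, with $\|u_k\|_{BV}\le\Capa(A_k)+\eps2^{-k}$, and let $w_k:=u_1\vee\dots\vee u_k$. Since $w_{k-1}\wedge u_k$ is admissible for $A_{k-1}$, \eqref{esub} gives
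$$
\|w_k\|_{BV}-\Capa(A_k)\le\|w_{k-1}\|_{BV}-\Capa(A_{k-1})+\eps2^{-k}.
$$
Thus $\|w_k\|_{BV}\le\Capa(A_k)+\eps$. The function $\sup_kw_k$ is admissible for $A$, and the first claim follows by lower semicontinuity. Finite subadditivity follows from \eqref{esub}, and countable subadditivity then follows from the first claim.

(b) Take admissible functions $u_k$, equal to $1$ a.e.\ on open sets $U_k$ containing the given set, with $\sum_k\|u_k\|_{BV}<\infty$. Then $N:=\bigcap_kU_k$ is polar. Let $X=F\oplus Y$. By (B4), for $\gamma_Y$-a.e.\ $y$ the functions $u_k(\cdot,y)$ tend to $0$ in $BV_{\rm loc}(\R^m)$ and equal $1$ a.e.\ on a neighbourhood of $N_y$. If $m=1$, this forces $N_y=\emptyset$. If $m\ge2$, it shows that the bounded subsets of $N_y$ have zero Euclidean $1$-capacity, so $\Haus{m-1}(N_y)=0$ by \cite[Lemma~5.12.3]{Zi}. Hence $\Haus{\infty-1}_F(N)=0$.
\end{proof}

\begin{lemma}\label{lpolar}
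Let $r_n\geq0$ be bounded Borel functions with $\sum_n\|r_n\|_2<\infty$. Then, for every $x$ outside a polar set, $T_tr_n(x)\to0$ as $n\to\infty$ for all $t>0$.
\end{lemma}

\begin{proof}
Passing to majorants, we can assume that each $r_n$ is lower semicontinuous. For $\tau>0$ let $\psi_\tau:=\sum_nT_\tau\Mx r_n$. This function is lower semicontinuous, and it belongs to $W^{1,2}(X,\gamma)$ by \eqref{estein}. For $l>0$, the function $1\wedge(\psi_\tau/l)$ is admissible for the open set $\{\psi_\tau>l\}$. Letting $l\to\infty$, we see that $\{\psi_\tau=\infty\}$ is polar. Since $T_tr_n\le T_\tau\Mx r_n$ everywhere for $t>\tau$, it is enough to discard the sets $\{\psi_{1/k}=\infty\}$, $k\ge1$.
\end{proof}

Taking all $r_n$ equal to the characteristic function of a $\gamma$-null set, we see that a change of the Borel representative of $E$ modifies the sets in Definition~\ref{ddens} only by polar sets.

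\section{Finite-dimensional facts}

In this section $X=\R^m$ and $\gamma=\gamma_m$. All constants are independent of $m$.

For $\lambda>0$, the set $K_\lambda$ of $\lambda$-Lipschitz functions is closed and convex in $L^2(\gamma_m)$. Let $J:L^2(\gamma_m)\to K_\lambda$ be the nearest point projection. It is characterized by
\begin{equation}\label{evar}
\int(f-Jf)(k-Jf)\,d\gamma\le0\qquad\forall k\in K_\lambda.
\end{equation}
By uniqueness, $J$ commutes with rotations. It also commutes with the addition of dummy variables: if $f$ is regarded as a function on $\R^m\times\R^{m'}$, then averaging in the second variable preserves $K_\lambda$ and does not increase the distance from $f$, so the projection of $f$ in $\R^{m+m'}$ is again $Jf$.

\begin{proposition}\label{pproj}
For $f_1,f_2\in L^2(\gamma_m)$ we have $\|Jf_1-Jf_2\|_1\le\|f_1-f_2\|_1$. For $f\in C_b^\infty(\R^m)$ we have
\begin{equation}\label{eproj}
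\lambda\,\gamma(\{f\ne Jf\})\le\|\nabla Jf\|_1\le\|\nabla f\|_1.
\end{equation}
\end{proposition}

\begin{proof}
For the first claim we use the argument of Crandall and Tartar \cite{CT}. Choosing $k=Jf\pm1$ in \eqref{evar}, we see that $J$ preserves integrals. It also preserves order. Indeed, let $f_1\le f_2$, $g_i:=Jf_i$ and $w:=(g_1-g_2)^+$. Use \eqref{evar} for $f_1$ with $k=g_1\wedge g_2=g_1-w$, and for $f_2$ with $k=g_1\vee g_2=g_2+w$. The sum of the two inequalities is
$$
\int(f_2-f_1)w\,d\gamma+\int w^2\,d\gamma\le0,
$$
so $w=0$. Therefore, for arbitrary $f_1,f_2$,
$$
\|Jf_1-Jf_2\|_1\le\int\bigl(J(f_1\vee f_2)-J(f_1\wedge f_2)\bigr)\,d\gamma=\|f_1-f_2\|_1.
$$

Now let $f\in C_b^\infty(\R^m)$ and $g:=Jf$. We use the Gaussian rotation of Maurey and Pisier \cite{Pi}. In $\R^m\times\R^m$, the projections of $f(x)$ and of $f(x\cos\theta+y\sin\theta)$ are $g(x)$ and $g(x\cos\theta+y\sin\theta)$. By the first claim in dimension $2m$,
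$$
\iint|g(x\cos\theta+y\sin\theta)-g(x)|\,d\gamma\,d\gamma\le\iint|f(x\cos\theta+y\sin\theta)-f(x)|\,d\gamma\,d\gamma.
$$
Divide by $\theta$ and let $\theta\downarrow0$. By Rademacher's theorem and dominated convergence, the two sides tend to $\sqrt{2/\pi}\,\|\nabla g\|_1$ and $\sqrt{2/\pi}\,\|\nabla f\|_1$. This is the second inequality in \eqref{eproj}.

For the first one, we show that $|\nabla g(x_0)|=\lambda$ at every differentiability point $x_0$ of $g$ with $f(x_0)\ne g(x_0)$. By symmetry we can assume $f(x_0)>g(x_0)$. Suppose that $|\nabla g(x_0)|<\lambda$, and put
$$
\psi(x):=g(x)-g(x_0)+\lambda|x-x_0|.
$$
This function is nondecreasing along the rays from $x_0$, and $\psi(x)\ge c|x-x_0|$ near $x_0$ for some $c>0$. Hence, for small $\eps>0$, the nonempty open set $\{\psi<\eps\}$ is contained in the open neighbourhood $\{f>g\}$ of $x_0$. The function
$$
k:=g+(\eps-\psi)^+=\max\{g,\ g(x_0)+\eps-\lambda|\cdot-x_0|\}
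$$
belongs to $K_\lambda$ and violates \eqref{evar}.
\end{proof}

At the price of a constant, the approximating function can be made smooth.

\begin{lemma}\label{lsmooth}
For $f\in C_b^\infty(\R^m)$ and $\lambda>0$ there is $\tilde f\in C^\infty_b(\R^m)$ with $|\tilde f|\le\lambda$, $|\nabla\tilde f|\le4\lambda$ and $\gamma(\{f\ne\tilde f\})\le2\|f\|_{BV}/\lambda$.
\end{lemma}

\begin{proof}
We can assume $f\not\equiv0$. Since $\nabla f=\nabla Jf$ a.e.\ on $\{f=Jf\}$, by \eqref{eproj} and Chebyshev's inequality there is a compact set
$$
C\subset\{f=Jf,\ |f|<\lambda,\ |\nabla f|\le\lambda\}\qquad\text{with}\qquad\gamma(\R^m\setminus C)\le2\|f\|_{BV}/\lambda.
$$
If $C$ is empty we take $\tilde f=0$. Otherwise let $C_r$ be the open $r$-neighbourhood of $C$, and fix $r$ so small that $|f|<\lambda$ and $|\nabla f|<2\lambda$ on $C_{3r}$.

Let $x,x'\in C_r$. If $|x-x'|\le4r$, the segment joining them lies in $C_{3r}$, so $|f(x)-f(x')|\le2\lambda|x-x'|$. If $|x-x'|>4r$, we pass through nearest points of $C$, on which $f$ is $\lambda$-Lipschitz, and obtain
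$$
|f(x)-f(x')|\le4\lambda r+\lambda(|x-x'|+2r)\le3\lambda|x-x'|.
$$
So $f|_{C_r}$ has a $3\lambda$-Lipschitz extension $f_1$ to $\R^m$, with $|f_1|\le\lambda$. Let $f_\eta$ be a mollification of $f_1$ at scale $\eta$, let $\phi\in C_c^\infty(C_r;[0,1])$ equal $1$ on $C$, and put $\tilde f:=\phi f+(1-\phi)f_\eta$. Then $\tilde f=f$ on $C$, $|\tilde f|\le\lambda$ and $|\nabla\tilde f|\le3\lambda+3\lambda\eta|\nabla\phi|$. It remains to take $\eta$ small.
\end{proof}

The next estimate produces a majorant of the maximal function with controlled variation.

\begin{proposition}\label{pmaj}
Let $v\in C_b^\infty(\R^m)$ with $0\le v\le1$, and let $\lambda\in(0,1)$, $\tau>0$. There is a bounded Lipschitz function $W\ge0$ such that
$$
W\ge T_tv-\lambda\quad\forall t\in(0,2\tau],\qquad\qquad\|W\|_{BV}\le2\Bigl(1+\log\frac1\lambda\Bigr)\|v\|_{BV}.
$$
\end{proposition}

\begin{proof}
Let $(b_s)$ be a standard Brownian motion in $\R^m$, and let
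$$
Z^x_t:=e^{-t}x+\sqrt2\int_0^te^{s-t}\,db_s
$$
be the Ornstein-Uhlenbeck process starting from $x$. Define
$$
V^x:=\max_{0\le t\le\tau}T_tv(Z_t^x),\qquad W(x):=\Ex\bigl[\max\{V^x,\,2v(x),\,\lambda\}\bigr]-\lambda.
$$
For $t\le\tau$ we have $W(x)+\lambda\ge\Ex[T_tv(Z^x_t)]=T_{2t}v(x)$, which is the first assertion.

For each path of $b$, the map $x\mapsto V^x$ is Lipschitz, with constant at most $\sup|\nabla v|$. Suppose that it is differentiable at $x$, and let $t$ be any time at which the maximum defining $V^x$ is attained. Then $x'\mapsto V^{x'}-T_tv(Z_t^{x'})$ has a minimum at $x$, so
\begin{equation}\label{eenv}
|\nabla V^x|=e^{-t}|\nabla T_tv|(Z^x_t)\le T_t|\nabla v|(Z_t^x).
\end{equation}

Now let $\xi$ have law $\gamma$ and be independent of $b$. The process $Z:=Z^\xi$ is stationary and reversible. Therefore
$$
M_s:=T_{\tau-s}v(Z_{\tau-s}),\qquad N_s:=T_{\tau-s}|\nabla v|(Z_{\tau-s}),\qquad s\in[0,\tau],
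$$
are bounded continuous martingales for the filtration of $s\mapsto Z_{\tau-s}$. Their final values are $v(\xi)$ and $|\nabla v|(\xi)$, and $V:=V^\xi=\max_sM_s$. Doob's inequality $\Pb(V\ge a)\le\|v\|_1/a$ and the bound $V\le1$ give
\begin{equation}\label{eW0}
\|W\|_1\le2\|v\|_1+\Ex[(V-\lambda)^+]\le\Bigl(2+\log\frac1\lambda\Bigr)\|v\|_1.
\end{equation}
Let $\rho(a):=\tau\wedge\inf\{s:\ M_s\ge a\}$, so that $M$ attains its maximum at the time $\rho(V)$, and let $Q:=\{V>\lambda,\ V>2M_\tau\}$. By Fubini's theorem and \eqref{eenv},
\begin{equation}\label{eW1}
\|\nabla W\|_1\le2\|\nabla v\|_1+\Ex[N_{\rho(V)}\chi_Q].
\end{equation}

The time $\rho(V)$ is not a stopping time, so we discretize the value of $V$. Fix $q>1$ and, for $k\ge0$, put $a_k:=\lambda q^k$, $\rho_k:=\rho(a_k)$ and
$$
Q_k:=Q\cap\{a_k\le V<a_{k+1}\},\qquad A_k:=\{a_k\le M_{\rho_k}<a_{k+1}\}.
$$
The event $A_k$ is determined at the stopping time $\rho_k$ and contains $Q_k$. On $A_k$ we have $M_{\rho_{k+1}}\le a_{k+1}$, because $M$ is continuous. On $Q_k$ we have $\rho_{k+1}=\tau$ and $M_\tau<a_{k+1}/2$. Thus, by optional stopping,
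\begin{align*}
\frac{a_{k+1}}2\,\Ex[N_{\rho_k}\chi_{Q_k}]&\le\Ex\bigl[N_{\rho_k}\chi_{A_k}(a_{k+1}-M_{\rho_{k+1}})\bigr]
=\Ex\bigl[N_{\rho_k}\chi_{A_k}(a_{k+1}-M_{\rho_k})\bigr]\\
&\le(a_{k+1}-a_k)\,\Ex[N_{\rho_k}]=(a_{k+1}-a_k)\|\nabla v\|_1.
\end{align*}
Since $Q_k$ is empty when $a_k>1$, summing over $k$ gives
$$
\Ex\Bigl[\sum_kN_{\rho_k}\chi_{Q_k}\Bigr]\le2\Bigl(1-\frac1q\Bigr)\Bigl(1+\frac{\log(1/\lambda)}{\log q}\Bigr)\|\nabla v\|_1.
$$
By the continuity of $M$, we have $\rho(a)\to\rho(V)$ as $a\uparrow V$. As $N$ is continuous too, the sum on the left converges to $N_{\rho(V)}\chi_Q$ when $q\downarrow1$. By Fatou's lemma,
$$
\Ex[N_{\rho(V)}\chi_Q]\le2\log(1/\lambda)\,\|\nabla v\|_1.
$$
Together with \eqref{eW0} and \eqref{eW1}, this proves the second assertion.
\end{proof}

\section{Lusin approximation of $BV$ functions}

We now return to a general Wiener space.

\begin{proof}[Proof of Theorem~\ref{tlusin}]
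(a) Let $u_n\in\Cyl(X)$ be as in (B2), and let $g_n:=Ju_n$. This is a well defined function of finitely many variables, because $J$ commutes with the addition of dummy variables, and it is $\lambda$-Lipschitz along $H$. Any two of the $u_n$ are functions on a common finite-dimensional space, so Proposition~\ref{pproj} shows that $(g_n)$ is a Cauchy sequence in $L^1$. Passing to a subsequence, we can assume that $(u_n)$ and $(g_n)$ converge $\gamma$-a.e.

The set where $\limsup_ng_n$ is finite is Borel, has full measure, and is invariant under translations by $H$. Define $g$ as this upper limit on that set, and as $0$ elsewhere. Then $g$ is $\lambda$-Lipschitz along $H$ at all points. By Fatou's lemma and \eqref{eproj},
$$
\lambda\,\gamma(\{u\ne g\})\le\liminf_{n\to\infty}\lambda\,\gamma(\{u_n\ne g_n\})\le|D_\gamma u|(X).
$$

(b) The functions $g_n$ above are bounded in $W^{1,2}(X,\gamma)$, by the Poincar\'e inequality, so $g\in W^{1,2}(X,\gamma)$. Taking $\lambda$ large, we are reduced to the case $u\in W^{1,1}(X,\gamma)$. Then $u=\sum_{k\ge0}f_k$ $\gamma$-a.e., with $f_k\in\Cyl(X)$ and $\|f_k\|_{BV}\le\eps4^{-k-1}$ for $k\ge1$. For $k\geq1$ let $\tilde f_k$ be given by Lemma~\ref{lsmooth} with $\lambda=2^{-k}$. The series $f_0+\sum_{k\ge1}\tilde f_k$ converges in $C^1_H(X)$, and its sum equals $u$ outside a set of measure at most $\sum_{k\ge1}2^{k+1}\eps4^{-k-1}=\eps/2$.
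\end{proof}

\begin{remark}{\rm
The constant in (a) cannot be lowered. Let $u=\chi_{S_h}$, with $h\in\tilde H$ a unit vector, so that $|D_\gamma u|(X)=1/\sqrt{2\pi}$. On each line parallel to $h$, a $\lambda$-Lipschitz function $g$ differs from $u$ a.e.\ on an interval of length $1/\lambda$ whose closure contains the jump point. Hence $\lambda\gamma(\{u\ne g\})\ge\lambda\gamma_1((0,1/\lambda))$, and the right hand side tends to $1/\sqrt{2\pi}$ as $\lambda\to\infty$.}
\end{remark}

\section{Pointwise convergence of $E_{x,t}$ to halfspaces}

Here we prove Theorem~\ref{tblow}. We first treat subgraphs, then sets which agree with a subgraph along a family of segments, and finally we use Theorem~\ref{tlusin} to reduce the general case to this one. In the next two statements $h\in\tilde H$ is a unit vector, $X=\R h\oplus Y$, $g\in C^1_H(Y)$ and $\Omega:=\{(z,y):\ z<g(y)\}$.

\begin{lemma}\label{lgraph}
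For $\gamma_Y$-a.e.\ $y$, the point $x=(g(y),y)$ satisfies $\gamma(\Omega_{x,t}\triangle S_{n_g(y)})\to0$ as $t\downarrow0$.
\end{lemma}

\begin{proof}
By the spectral theorem,
$$
\int_0^\infty\|\partial_sT^Y_sg\|_2^2\,ds=\frac12\|\nabla g\|_2^2<\infty.
$$
Let $\psi(s,y)$ be a jointly measurable version of $\partial_sT_s^Yg$. For $\gamma_Y$-a.e.\ $y$ we have $\psi(\cdot,y)\in L^2(0,\infty)$ and $T^Y_tg(y)-g(y)=\int_0^t\psi(s,y)\,ds$ for all rational $t>0$. This identity then holds for all $t$, since both sides are continuous in $t$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{emean}
T_t^Yg(y)-g(y)=o(\sqrt t)\qquad\text{as $t\downarrow0$.}
\end{equation}

Fix such a $y$, and put $k:=\nabla g(y)$ and
$$
g_t(y'):=\frac{g(e^{-t}y+\sigma_ty')-e^{-t}g(y)}{\sigma_t}.
$$
The mean of $g_t$ tends to $0$, by \eqref{emean} and since $1-e^{-t}=o(\sigma_t)$. By the Poincar\'e inequality, the variance of $g_t-\hat k$ is at most
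$$
\int_Y|\nabla g(e^{-t}y+\sigma_ty')-k|^2\,d\gamma_Y(y'),
$$
which tends to $0$ because $\nabla g$ is bounded and continuous. Hence $g_t\to\hat k$ in $L^2(\gamma_Y)$. Now $\Omega_{x,t}=\{(z',y'):\ z'<g_t(y')\}$ and, up to a null set, $S_{n_g(y)}=\{(z',y'):\ z'<\hat k(y')\}$. The measure of their symmetric difference is therefore at most $\int_Y|g_t-\hat k|\,d\gamma_Y$.
\end{proof}

\begin{proposition}\label{ppiece}
Let $E\subset X$ be a Borel set, let $a<b$, and consider the Borel set
$$
Q:=\bigl\{y\in Y:\ a<g(y)<b,\ \ \Leb{1}\bigl((E_y\triangle\Omega_y)\cap(a,b)\bigr)=0\bigr\}.
$$
For $\gamma_Y$-a.e.\ $y\in Q$, the point $x=(g(y),y)$ satisfies $\gamma(E_{x,t}\triangle S_{n_g(y)})\to0$ as $t\downarrow0$.
\end{proposition}

\begin{proof}
Integrating first along $h$ in Mehler's formula, we find
$$
\gamma(E_{x,t}\triangle\Omega_{x,t})=T_t\chi_{E\triangle\Omega}(x)\le T^Y_t\chi_{Y\setminus Q}(y)+\gamma_1\bigl(\{z':\ e^{-t}g(y)+\sigma_tz'\notin(a,b)\}\bigr).
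$$
The last term tends to $0$ for all $y\in Q$. The previous one tends to $0$ for $\gamma_Y$-a.e.\ $y\in Q$, by \eqref{eae}. We conclude by Lemma~\ref{lgraph}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tblow}]
Fix a unit vector $h\in\tilde H$ and write $X=\R h\oplus Y$. For rational numbers $a<b$ put
$$
f_{a,b}(y):=a+\int_a^b\chi_E(z,y)\,dz.
$$
If $u_n\in\Cyl(X)$ approximate $\chi_E$ as in (B2), the functions $a+\int_a^bu_n(z,\cdot)\,dz$ converge to $f_{a,b}$ in $L^1(\gamma_Y)$. Their gradients are bounded in $L^1(\gamma_Y)$ by $\|\nabla u_n\|_1/\min_{[a,b]}G_1$. Hence $f_{a,b}\in BV(Y,\gamma_Y)$. By Theorem~\ref{tlusin}(b) there are $g_{a,b,j}\in C^1_H(Y)$, $j\ge1$, such that for $\gamma_Y$-a.e.\ $y$ we have $f_{a,b}(y)=g_{a,b,j}(y)$ for some $j$.

Let $Q_{a,b,j}$ be the set of Proposition~\ref{ppiece} associated with $a$, $b$ and $g_{a,b,j}$. Remove from it a Borel null set, so that the conclusion of that proposition holds at all the remaining points. Then define the Borel set
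$$
\Sigma_h:=\bigcup_{a,b,j}\{(g_{a,b,j}(y),y):\ y\in Q_{a,b,j}\}.
$$

By (B4), for $\gamma_Y$-a.e.\ $y$ the section $E_y$ is equivalent to a locally finite union of intervals with disjoint closures, and $|D_{\gamma_1}\chi_{E_y}|$ is carried by their endpoints. If $z$ is a right endpoint, there are rationals $a<z<b$ such that $E_y\cap(a,b)$ is equivalent to $(a,z)$, and then $z=f_{a,b}(y)$. It follows that, for $\gamma_Y$-a.e.\ $y$, all right endpoints belong to $(\Sigma_h)_y$. Left endpoints are covered in the same way by $\Sigma_{-h}$. By (B4) again, $\langle\nu_E,h\rangle=0$ $|D_\gamma\chi_E|$-a.e.\ outside $\Sigma_h\cup\Sigma_{-h}$.

Let now $(h_i)\subset\tilde H$ be an orthonormal basis of $H$. Since $|\nu_E|=1$, the measure $|D_\gamma\chi_E|$ is concentrated on $\Sigma':=\bigcup_i(\Sigma_{h_i}\cup\Sigma_{-h_i})$. Each $x\in\Sigma'$ lies on one of our countably many graphs, and $E_{x,t}$ converges in measure to $S_{n(x)}$, where $n(x)$ is a unit normal to that graph at $x$.

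It remains to identify $n$. By \eqref{eAFR}, there is a sequence of times along which $E_{x,t}$ converges in measure to $S_{\nu_E(x)}$ for $|D_\gamma\chi_E|$-a.e.\ $x$. Distinct unit vectors give halfspaces which are not equivalent, so $n=\nu_E$ $|D_\gamma\chi_E|$-a.e. We obtain $\Sigma$ by removing from $\Sigma'$ a Borel $|D_\gamma\chi_E|$-null set.
\end{proof}

\section{Points of density $0$ and $1$}

This section is devoted to Theorem~\ref{tdens}. We start with the capacitary maximal inequality.

\begin{proposition}\label{pmax}
Let $v\in BV(X,\gamma)$ be a Borel function with $0\le v\le1$, and let $\lambda\in(0,1)$. Then
$$
\Capa(\{\Mx v>2\lambda\})\le c(\lambda)\|v\|_{BV},\qquad c(\lambda):=\frac2\lambda\Bigl(1+\log\frac1\lambda\Bigr).
$$
\end{proposition}

\begin{proof}
Suppose first that $v\in\Cyl(X)$, and let $W$ be given by Proposition~\ref{pmaj}, regarded as a function on $X$. Then $1\wedge(W/\lambda)$ equals $1$ on the open set $\{\sup_{t\le2\tau}T_tv>2\lambda\}$. We let $\tau\to\infty$ and use Lemma~\ref{lcap}(a).

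In general, choose $v_n\in\Cyl(X)$ with $0\le v_n\le1$, $\|v_n\|_{BV}\to\|v\|_{BV}$ and $\sum_n\|v_n-v\|_2<\infty$. By Lemma~\ref{lpolar}, outside a polar set $T_tv_n\to T_tv$ for all $t>0$. Hence, up to a polar set,
$$
\{\Mx v>2\lambda\}\subset\bigcup_k\bigcap_{n\ge k}\{\Mx v_n>2\lambda\}.
$$
This is an increasing union of sets of capacity at most $c(\lambda)\|v\|_{BV}$, so Lemma~\ref{lcap}(a) applies again.
\end{proof}

Theorem~\ref{tdens} is the case $N=X\setminus\Sigma$ of the next result.

\begin{proposition}\label{pnull}
Let $E$ be a Borel set of finite perimeter, and let $N$ be a Borel set with $|D_\gamma\chi_E|(N)=0$. Then $\partial^*E\cap N$ is polar.
\end{proposition}

\begin{proof}
Put $\mu:=|D_\gamma\chi_E|$ and
$$
d(x):=\min\Bigl\{\limsup_{t\downarrow0}T_t\chi_E(x),\ \limsup_{t\downarrow0}T_t\chi_{X\setminus E}(x)\Bigr\},
$$
so that $\partial^*E=\{d>0\}$. We claim that, for every open set $O$ and every $\lambda\in(0,1)$,
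\begin{equation}\label{eloc}
\Capa(O\cap\{d>4\lambda\})\le2c(\lambda)\,\mu(O).
\end{equation}
Given this, the outer regularity of $\mu$ shows that $N\cap\{d>4\lambda\}$ is polar for each $\lambda$, and the proposition follows.

Let $O_k:=\{{\rm dist}(\cdot,X\setminus O)>1/k\}$ and $\phi:=1\wedge k\,{\rm dist}(\cdot,X\setminus O)$, the distance being that of $X$. Since $\phi$ is Lipschitz, it is a Sobolev function with bounded gradient. Let $u_n\in\Cyl(X)$ approximate $\chi_E$ as in (B2), with $0\le u_n\le1$, and put
$$
v_n:=\phi\,|\chi_E-u_n|.
$$
This function is the $L^1$ limit of $\phi|u_j-u_n|$ as $j\to\infty$. Hence (B2) gives
$$
\|v_n\|_{BV}\le\int_X\phi\,d\mu+\int_X\phi|\nabla u_n|\,d\gamma+(1+\|\nabla\phi\|_\infty)\|\chi_E-u_n\|_1,
$$
and therefore $\limsup_n\|v_n\|_{BV}\le2\mu(O)$.

Fix $n$ and $x\in O_k$, and let $\alpha:=u_n(x)$. We have
$$
|\chi_E-\alpha|\le v_n+(1-\phi)+|u_n-\alpha|,
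$$
where the last two terms are continuous and vanish at $x$. Thus
$$
\limsup_{t\downarrow0}T_t|\chi_E-\alpha|(x)\le\Mx v_n(x).
$$
If $\alpha\le1/2$ then $\chi_E\le2|\chi_E-\alpha|$, while if $\alpha\ge1/2$ then $\chi_{X\setminus E}\le2|\chi_E-\alpha|$. In both cases $d(x)\le2\Mx v_n(x)$. By Proposition~\ref{pmax},
$$
\Capa(O_k\cap\{d>4\lambda\})\le c(\lambda)\|v_n\|_{BV}.
$$
Letting first $n\to\infty$ and then $k\to\infty$, we obtain \eqref{eloc}.
\end{proof}

\section{Representation of the perimeter and Federer's criterion}

We now prove Theorem~\ref{tfed}. The main point left is that, along almost every line, one cannot pass from density $0$ to density $1$ without meeting $\partial^*E$. The scheme of the argument is Federer's (see \cite[4.5.11]{Fe} and \cite[Section~5.11]{EG}), with the symmetry of the semigroup in place of his covering estimate.

Let $E$ be any Borel set, let $t_j:=1/j$, and define the Borel sets
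$$
A^i:=\Bigl\{x:\ \lim_{j\to\infty}T_{t_j}\chi_E(x)=i\Bigr\}\quad(i=0,1),\qquad B:=X\setminus(A^0\cup A^1).
$$
Then $B\subset\partial^*E$. By \eqref{eae}, $A^1$ and $A^0$ are $\gamma$-equivalent to $E$ and $X\setminus E$ respectively.

\begin{lemma}\label{llines}
Let $h\in\tilde H$ be a unit vector and $X=\R h\oplus Y$. For $\gamma_Y$-a.e.\ $y$, the function $\chi_{E_y}$ is $\Leb{1}$-a.e.\ constant on each open interval disjoint from $B_y$.
\end{lemma}

\begin{proof}
For $i=0,1$ and $k\ge1$ let
$$
K^{i,k}:=\Bigl\{x:\ |T_{t_j}\chi_E(x)-i|\le\frac15\quad\forall j\ge k\Bigr\}.
$$
These Borel sets satisfy $A^i\subset\bigcup_kK^{i,k}$ and $K^{i,k}\cap A^{1-i}=\emptyset$. All their sections $K^{i,k}_y$ are closed, because $z\mapsto T_t\chi_E(z,y)$ is the integral of a bounded function against the one-dimensional Mehler kernel, and so is continuous.

We claim that, for $\gamma_Y$-a.e.\ $y$ and all $i$, $k$,
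\begin{equation}\label{eclaim}
\text{no point of $K^{i,k}_y$ is an endpoint of an open interval contained in $A^{1-i}_y$.}
\end{equation}
Exchanging $E$ with its complement and $h$ with $-h$, it is enough to treat $i=0$ and left endpoints. So it suffices to prove that, for rational $a$ and $\delta>0$, the Borel set
$$
D:=\bigl\{(z,y)\in K^{0,k}:\ a\le z\le a+\delta,\ \ \Leb{1}\bigl((z,z+2\delta)\setminus E_y\bigr)=0\bigr\}
$$
has $\gamma_Y$-negligible projection on $Y$. Suppose not. By the Jankov-von Neumann selection theorem \cite[18.1]{Ke}, there are a Borel set $Q\subset Y$ with $\gamma_Y(Q)>0$ and a Borel function $g:Q\to[a,a+\delta]$ whose graph lies in $D$.

If $y,y'\in Q$ and $g(y')\le g(y)$, then $E_{y'}$ contains almost all of the interval $(g(y),g(y)+\delta)$. Put
$$
\beta_t:=\min_{a\le z\le a+\delta}\gamma_1\bigl(\{z':\ z<e^{-t}z+\sigma_tz'<z+\delta\}\bigr),
$$
so that $\beta_t\to1/2$ as $t\downarrow0$. Let $\pi_t$ be the law of $(y,e^{-t}y+\sigma_tw)$ under $\gamma_Y(dy)\otimes\gamma_Y(dw)$; it is a symmetric measure on $Y\times Y$. For $t=t_j$ with $j\ge k$ we obtain
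\begin{align*}
\frac15\gamma_Y(Q)&\ge\int_QT_t\chi_E(g(y),y)\,d\gamma_Y(y)\\
&\ge\beta_t\,\pi_t\bigl(\{(y,y')\in Q\times Q:\ g(y')\le g(y)\}\bigr)\\
&\ge\frac{\beta_t}2\,\pi_t(Q\times Q)=\frac{\beta_t}2\int_QT_t^Y\chi_Q\,d\gamma_Y.
\end{align*}
The last expression tends to $\gamma_Y(Q)/4$, a contradiction. This proves the claim.

Fix $y$ such that \eqref{eclaim} holds and $A^1_y$ is equivalent to $E_y$. Let $I\subset A^0_y\cup A^1_y$ be an open interval, and let $C$ be the set of points of $I$ at which $\chi_{A^1_y}$ is not locally constant. It is enough to show that $C$ is empty. The set $C$ is relatively closed in $I$ and is covered by the closed sets $K^{i,k}_y$. If $C\neq\emptyset$, Baire's theorem provides $i$, $k$ and an open interval $I'\subset I$ with
$$
\emptyset\ne C\cap I'\subset K_y^{i,k}.
$$
Since $I'$ meets $C$, it contains a point $z_0\in A_y^{1-i}$, and $z_0\notin C$ because $K^{i,k}\cap A^{1-i}=\emptyset$. The component of $I'\setminus C$ containing $z_0$ is contained in $A^{1-i}_y$ and has an endpoint in $C\cap I'$. This contradicts \eqref{eclaim}.
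\end{proof}

\begin{proof}[Proof of Theorem~\ref{tfed}]
\emph{Step 1: $P_\gamma(E)\le\Haus{\infty-1}(\partial^*E)$ for every Borel set $E$.} We show that $P_\gamma(E)\le\Haus{\infty-1}(B)$, assuming as we may that the right hand side is finite. For a unit vector $h\in\tilde H$ we have
$$
\int_Y\sum_{z\in B_y}G_1(z)\,d\gamma_Y(y)=\Haus{\infty-1}_{\R h}(B)<\infty,
$$
so $B_y$ is locally finite for a.e.\ $y$. By Lemma~\ref{llines}, on almost every line parallel to $h$ the variation measure of $\chi_E$ is bounded by the counting measure of the section of $B$.

Now let $F\subset\tilde H$ have orthonormal basis $h_1,\dots,h_m$, and write $X=F\oplus Y$. We apply the above to each $h_i$, and use Fubini's theorem and the description of $BV$ functions by one-dimensional sections \cite[Section~3.11]{AFP}. For $\gamma_Y$-a.e.\ $y$ we find that $E_y\subset\R^m$ has locally finite perimeter and that $|D\chi_{E_y}|$ is concentrated on $B_y$. By De~Giorgi's theorem $|D\chi_{E_y}|\le\Haus{m-1}$, whence $|D\chi_{E_y}|\le\Haus{m-1}\res B_y$. If $\phi_i\in\Cyl(X)$ and $\sum_i\phi_i^2\le1$, an integration by parts in each section gives
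$$
\int_E\sum_{i=1}^m(\partial_{h_i}\phi_i-\hat h_i\phi_i)\,d\gamma\le\int_Y\int_{B_y}G_m\,d\Haus{m-1}\,d\gamma_Y(y)\le\Haus{\infty-1}(B).
$$
We conclude by (B1).

In particular, \eqref{efed} holds if $P_\gamma(E)=\infty$. From now on $E$ has finite perimeter.

\smallskip
\emph{Step 2: proof of \eqref{erep}.} The set $\Sigma$ carries $|D_\gamma\chi_E|$ and is contained in the set appearing in \eqref{eAF} (see \cite[Theorem~1.3]{AF}). Hence $|D_\gamma\chi_E|=\Haus{\infty-1}\res\Sigma$. By Theorem~\ref{tdens} and Lemma~\ref{lcap}(b), there is a polar Borel set $N$ with $\Haus{\infty-1}(N)=0$ and
\begin{equation}\label{esand}
\Sigma\subset E^{1/2}\subset\partial^*E\subset\Sigma\cup N.
\end{equation}
This gives \eqref{erep} and the first equality in \eqref{efed}.

\smallskip
\emph{Step 3: the measure $\Haus{\infty-1}_{FDP}$.} Let $F\subset H$ be any subspace of finite dimension $m$. We change the ambient space so as to make the projection on $F$ continuous. Let $Y$ be the closure of $F^\perp$ in $X$, and consider the Wiener space $X':=F\times Y$ with the measure $\gamma':=\gamma_m\otimes\gamma_{F^\perp}$. In this space $F\times\{0\}$ is contained in the analogue of $\tilde H$.

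The continuous linear map $\iota(z,y):=z+y$ sends $\gamma'$ to $\gamma$, and is an isometry between the two Cameron-Martin spaces. By (B2), composition with $\iota$ does not increase the $L^1$ norm or the total variation. So $E':=\iota^{-1}(E)$ satisfies $P_{\gamma'}(E')\le P_\gamma(E)$, and preimages of polar sets are polar. By Mehler's formula, $T_t\chi_{E'}=(T_t\chi_E)\circ\iota$ everywhere, so $\partial^*E'=\iota^{-1}(\partial^*E)$. Finally, by definition, $\Haus{\infty-1}_F(A)$ equals the corresponding measure of $\iota^{-1}(A)$ in $X'$, for every Borel set $A$.

Lemma~\ref{lcap}(b) and Step 2, applied in $X'$, now give
$$
\Haus{\infty-1}_F(N)=0,\qquad\Haus{\infty-1}_F(\Sigma)\le P_{\gamma'}(E')\le P_\gamma(E).
$$
Since $F$ is arbitrary, $N$ is $\Haus{\infty-1}_{FDP}$-negligible, and the same argument applies to any polar Borel set. Moreover, the measure $\Haus{\infty-1}_{FDP}\res\Sigma$ dominates $\Haus{\infty-1}\res\Sigma=|D_\gamma\chi_E|$ and has total mass at most $P_\gamma(E)$, so the two measures coincide. The remaining assertions follow from \eqref{esand}.
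\end{proof}

\section{One-sided values of $BV$ functions}

\begin{proof}[Proof of Corollary~\ref{cbv}]
By (B3) there is a countable dense set $D\subset\R$ such that $\{u>s\}$ has finite perimeter for all $s\in D$. Let $\Sigma_s$ be the corresponding sets of Theorem~\ref{tblow}, and fix $x$ outside the polar set $\bigcup_{s\in D}(\partial^*\{u>s\}\setminus\Sigma_s)$. Put $u_t:=u(e^{-t}x+\sigma_t\,\cdot\,)$.

For each $s\in D$, the sets $\{u_t>s\}=\{u>s\}_{x,t}$ converge in measure to a set $L_s$, which is $X$, $\emptyset$ or a halfspace through the origin. Up to null sets, $L_s$ is nonincreasing in $s$. All the halfspaces that occur have measure $1/2$, so they coincide with a single $S_\nu$; if none occurs, we choose $\nu$ arbitrarily. Define
$$
u^-(x):=\sup\{s\in D:\ L_s=X\},\qquad u^+(x):=\inf\{s\in D:\ L_s=\emptyset\},
$$
and $\bar u:=u^+(x)\chi_{S_\nu}+u^-(x)\chi_{X\setminus S_\nu}$. By monotonicity and the density of $D$, the sets $\{u_t>s\}$ converge in measure to $\{\bar u>s\}$ for all real $s\ne u^\pm(x)$. Since $u$ is bounded,
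$$
\|u_t-\bar u\|_1=\int_\R\gamma\bigl(\{u_t>s\}\triangle\{\bar u>s\}\bigr)\,ds\to0.
$$
Finally, if $u^-(x)<u^+(x)$, then $x\in\Sigma_s$ for some $s\in D$. This gives the covering by graphs.
\end{proof}

\section{Appendix: The reduced boundary}

Let $E$ have finite and positive perimeter, and put $\mu:=|D_\gamma\chi_E|$. Let $T_t^*$ be the adjoint of $T_t$, acting on measures, and let $\theta_t$ be the density of $T_t^*D_\gamma\chi_E$ with respect to $T_t^*\mu$. In \cite[Definition~7.2]{AMP} the reduced boundary is defined as the set of points $x$ at which $T_t\theta_t(x)$ converges to a unit vector as $t\downarrow0$, and it is asked whether this set carries $\mu$.

Each $\theta_t$ is determined only almost everywhere, and there are uncountably many times, so versions have to be specified. We start from arbitrary Borel versions $\tilde\theta_t$, with $|\tilde\theta_t|\le1$, and put
$$
\theta_t(x):=\lim_{s\downarrow t,\ s\in\Q,\ s>t}T_{s-t}\tilde\theta_s(x)
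$$
where this limit exists, and $\theta_t(x):=0$ elsewhere. The question is then answered by Rota's argument \cite{Ro}, applied with initial distribution $\mu$.

\begin{proposition}
For each $t>0$ we have $\theta_t=\tilde\theta_t$ $T_t^*\mu$-a.e. Moreover,
$$
\lim_{t\downarrow0}T_t\theta_t(x)=\nu_E(x)\qquad\text{for $\mu$-a.e.\ $x$.}
$$
\end{proposition}

\begin{proof}
Let $(Z_t)$ be the Ornstein-Uhlenbeck process in $X$, with continuous paths. Let $\Pb_x$ be its law when $Z_0=x$, and let $\Pb_\mu:=\mu(X)^{-1}\int\Pb_x\,d\mu(x)$. Put ${\mathcal G}_t:=\sigma(Z_s:\ s\ge t)$. By the definition of $\tilde\theta_t$ and the Markov property,
$$
\tilde\theta_t(Z_t)=\Ex_\mu[\nu_E(Z_0)\,|\,Z_t]=\Ex_\mu[\nu_E(Z_0)\,|\,{\mathcal G}_t].
$$
This is a bounded $H$-valued reverse martingale. By the regularization theorem for martingales, $\Pb_\mu$-a.s.\ the limits
$$
L_t:=\lim_{s\downarrow t,\ s\in\Q,\ s>t}\tilde\theta_s(Z_s)
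$$
exist for all $t\ge0$, and then $L_t\to L_0$ as $t\downarrow0$. By the continuity of paths, ${\mathcal G}_t$ is generated by $\bigcup_{s>t}{\mathcal G}_s$. Hence $L_0=\nu_E(Z_0)$ a.s., and $L_t=\tilde\theta_t(Z_t)$ a.s.\ for each fixed $t>0$.

Since $T_{s-t}\tilde\theta_s(Z_t)=\Ex_\mu[\tilde\theta_s(Z_s)\,|\,Z_t]$, dominated convergence for conditional expectations gives
$$
\theta_t(Z_t)=\Ex_\mu[L_t\,|\,Z_t]=\tilde\theta_t(Z_t)\qquad\text{$\Pb_\mu$-a.s.,}
$$
which is the first assertion.

For $\mu$-a.e.\ $x$, it is true $\Pb_x$-a.s.\ that all the limits $L_t$ exist and that $L_0=\nu_E(x)$. For such an $x$ and for every $t>0$, the same argument under $\Pb_x$ gives $\theta_t(Z_t)=\Ex_x[L_t\,|\,Z_t]$. Therefore $T_t\theta_t(x)=\Ex_x[L_t]$, and this tends to $\nu_E(x)$ by dominated convergence.
\end{proof}

\end{document}
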